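\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,tikz-cd}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\setlist[enumerate,1]{label=(\roman*)}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}

\def\P{\mathbb{P}}
\def\EE{\mathcal E}
\def\II{\mathcal I}
\def\MM{\mathcal M}
\def\OO{\mathcal O}
\def\PP{\mathcal P}
\def\Kv{K^{\mathrm{vir}}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\divi}{div}

\begin{document}

\title[A log wall-crossing/MMP correspondence]{A logarithmic wall-crossing/MMP correspondence on $\P^3$}
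\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rezaee found a Bridgeland wall on $\P^3$ at which a smooth moduli space acquires a new component and a non-$\mathbb Q$-factorial main component. We show that, for every primitive class, wall-crossing on $\P^3$ is nevertheless governed by the Minimal Model Program of a pair. Each generically unobstructed component carries a natural effective divisor $\Delta$, and each wall is either crepant for $K+\Delta$ or has a direction in which $K+\Delta$ decreases. In that direction, a moduli space which is a semi-log canonical local complete intersection of the expected dimension keeps these properties, no new component is attached to it, and the wall-crossing is a step of the log MMP. For space curves of any degree, and any genus outside a narrow band, we construct a path starting at the Hilbert scheme which crosses all its walls in this direction. It ends at a moduli space which is empty or has nef virtual canonical bundle.
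\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On $\P^2$ and on K3 surfaces, varying a Bridgeland stability condition runs the Minimal Model Program of a moduli space of sheaves (\cite{ABCH,LZ,BM}). On $\P^3$, Rezaee \cite{R1} found a wall with a smooth moduli space on one side and a reducible one on the other; the wall induces a small contraction of the first, and a divisorial contraction of the main component of the second. This raises the question of what birational law, if any, wall-crossing on a threefold obeys. Our answer is that one has to add a boundary divisor, which remembers the obstructions, and to cross each wall in the correct direction.

Fix a primitive class $v$, different from $\pm[\OO_x]$. For generic $\sigma$, the moduli space $\MM_\sigma(v)$ has expected dimension $1-\chi(v,v)$, and carries the \emph{virtual canonical bundle} $\Kv=\det\RHom(E,E)$. Put
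\[
\langle A,B\rangle=\chi(A,B)-\chi(B,A).
\]
Let $\sigma_0$ be on a wall, with $\sigma_+$ and $\sigma_-$ in the adjacent chambers. Roughly, we call the wall-crossing from $\sigma_+$ to $\sigma_-$ \emph{negative} if $\langle A,v\rangle>0$ for the subobjects $A$ which become destabilizing (Definition \ref{def:neg}). At a general point of a wall, either one of the two directions is negative, or all these numbers vanish and the wall is crepant.

\begin{thm}[See Proposition \ref{prop:adj} and Theorem \ref{thm:pair}]\label{thm:A}
The normalization $X$ of a generically unobstructed component of $\MM_\sigma(v)$ carries a natural effective integral divisor $\Delta$ with $K_X+\Delta=\Kv|_X$. Let $(X_+,\Delta_+)$ be such a pair for $\sigma_+$, and suppose that the wall-crossing to $\sigma_-$ is negative. Then $-(K_{X_+}+\Delta_+)$ is ample over $\MM_{\sigma_0}(v)$. Unless the whole component is destabilized, there is a diagram
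\begin{center}
\begin{tikzcd}[column sep=small]
(X_+,\Delta_+)\arrow[rr,dashed]\arrow[dr,"\phi_+"'] & & (X_-,\Delta_-)\arrow[dl,"\phi_-"]\\
& \MM_{\sigma_0}(v)
\end{tikzcd}
\end{center}
with the following properties:
\begin{itemize}
\item $K_{X_-}+\Delta_-$ is ample over $\MM_{\sigma_0}(v)$,
\item no discrepancy decreases, and those over the destabilized locus increase by at least $2$,
\item if $(X_+,\Delta_+)$ is log canonical, then $(X_-,\Delta_-)$ is its log canonical model over $\MM_{\sigma_0}(v)$.
\end{itemize}
\end{thm}

Although the pair lives on one component, it detects the other components and the scheme structure. This gives a statement about the moduli spaces themselves:

\begin{thm}[See Theorem \ref{thm:slc}]\label{thm:B}
Consider a negative wall-crossing, and suppose that $\MM_{\sigma_+}(v)$ is a local complete intersection of the expected dimension with semi-log canonical (resp.\ canonical, terminal) singularities. Then its strict transform is a union of connected components of $\MM_{\sigma_-}(v)$, and is again a local complete intersection of the expected dimension with semi-log canonical (resp.\ canonical, terminal) singularities. The same holds over any open subset of $\MM_{\sigma_0}(v)$.
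\end{thm}

Nothing is assumed about the number of Jordan--H\"older factors, their moduli, or the Ext groups between them. Thus a new component can be attached to a smooth moduli space of the expected dimension only by crossing a wall \emph{against} the direction of the MMP. This is what happens in \cite{R1}. Read in the opposite direction, Rezaee's diagram is the passage to the relative canonical model of a pair (Section \ref{sec:genus4}).

Our third result arranges negative wall-crossings into a program. A curve of degree $d\geq 1$ and arithmetic genus $g$ has $\ch(\II_C)=(1,0,-d,e)$, where $e=2d+g-1$.

\begin{thm}[See Theorem \ref{thm:path}]\label{thm:C}
Let $v=(1,0,-d,e)$. In each of the following cases there is a path of stability conditions which starts in the chamber of the Hilbert scheme and crosses finitely many walls, all in the negative direction:
\begin{itemize}
\item if $e>0$ and $9e^2>8d^3$, the last moduli space is empty,
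\item if $9e^2<8(d-\frac{11}{6})^3$, then $\Kv$ is nef on the last moduli space (which may be empty).
\end{itemize}
Along the path, the Bayer--Macr\`i class moves on a straight line in the direction of $\Kv$.
\end{thm}

The first case contains all complete intersections. The second contains the curves of any fixed genus and large degree. Theorem \ref{thm:A} applies, at every wall of the path, to any component of the Hilbert scheme containing a smooth curve with $\mathrm H^1(N_C)=0$, for as long as this component survives.

\subsection{Virtual versus actual birational geometry}

The closest earlier work is Toda's \cite{To}. On a Calabi--Yau threefold, he interprets certain wall-crossings, including those for stable pairs, as d-critical flips which decrease a virtual canonical bundle. We take this point of view from him. A d-critical flip says nothing about the birational geometry of the underlying spaces. Our main point is that on $\P^3$ the virtual inequality controls actual pairs and actual singularities.

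For rank two sheaves on a surface, Yamada \cite{Ya} obtained $K$-flips by moving the polarization towards the canonical class. The path in Theorem \ref{thm:C} is an analogue of this, and a version of the attractor flow of the physics literature (\cite{De}). The discrepancies of $(X,\Delta)$ are a variant of the Jacobian discrepancies of \cite{dFD}; see \cite{dFE} for a related use of inversion of adjunction.

Let us also say what is not proved. When $(X_+,\Delta_+)$ is not log canonical, we do not exclude that a divisor is extracted, though its discrepancy must be at most $-2$. On generically obstructed components we only have the statements about $\Kv$. We do not claim that our contractions have relative Picard rank one, that the contraction at which a component disappears has positive-dimensional fibers, or that every birational model is a moduli space. Finally, Theorem \ref{thm:C} leaves open a band of genera of width about $2.6\sqrt d$, as well as the negative genera with $e\leq0$ which fail the second inequality.

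\medskip
\noindent\textbf{Strategy of the proof.}
The BMT inequality shows that stable objects have no $\Ext^3$. Hence the moduli space is locally cut out by the expected number of equations. Taking residues along these equations one at a time shows that $\Delta$ is effective. Inversion of adjunction, applied at each step, shows that $(X,\Delta)$ is log canonical exactly where the whole moduli space is a semi-log canonical complete intersection of the expected dimension (Section \ref{sec:boundary}). In Section \ref{sec:bir}, we join the $\sigma_+$-stable and $\sigma_-$-stable limits of a one-parameter family by elementary modifications. Each of them changes $\Kv$ by a number $\langle A,v\rangle$, and at a negative wall these numbers are positive. So discrepancies increase, and Theorems \ref{thm:A} and \ref{thm:B} follow. For Theorem \ref{thm:C}, we encode a stability condition by a cubic polynomial and follow its roots (Section \ref{sec:walls}).

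\medskip
\noindent\textbf{Notation.}
\begin{center}
\begin{tabular}{r l}
$\MM_\sigma(v)$: & the good moduli space of $\sigma$-semistable objects of class $v$\\
$\MM_+,\MM_0,\MM_-$: & these spaces for $\sigma_+,\sigma_0,\sigma_-$\\
$\langle A,B\rangle$: & the number $\chi(A,B)-\chi(B,A)$\\
$\theta_\sigma$: & the linear form $w\mapsto\Imm\bigl(Z(w)/Z(v)\bigr)$, for $Z$ the central charge of $\sigma$\\
$a(D,X,\Delta)$: & the discrepancy of a prime divisor $D$ over a pair $(X,\Delta)$
\end{tabular}
\end{center}

\medskip
\noindent\textbf{Conventions.}
We work over $\mathbb C$. Moduli spaces are algebraic spaces with their natural, possibly non-reduced, structure. The divisor $\Delta$ of a pair may have coefficients greater than $1$. Singularities of pairs are as in \cite{Ko}, and are checked \'etale locally.

\section{Bridgeland stability on $\P^3$ and the virtual canonical bundle}

In this section, we collect the results we use on stability conditions, and describe the moduli spaces locally.

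\subsection{Stability conditions and moduli spaces}

We use the stability conditions $\sigma_{\alpha,\beta,s}$ of \cite{BMT,M,BMS}, where $\alpha,s>0$ and $\beta\in\mathbb R$. With $\ch^\beta=e^{-\beta H}\ch$ and $a=(s+\frac16)\alpha^2$, the central charge is
\[
Z=-\ch_3^\beta+a\ch_1^\beta+i\Bigl(\ch_2^\beta-\frac{\alpha^2}{2}\ch_0^\beta\Bigr).
\]
By construction, tensoring with $\OO(1)$ takes $\sigma_{\alpha,\beta,s}$ to $\sigma_{\alpha,\beta+1,s}$.

\begin{thm}[{\cite{M}, \cite[Section 8]{BMS}}]\label{thm:BMT}
The $\sigma_{\alpha,\beta,s}$ form a continuous family of stability conditions with the support property. For $\alpha^2\leq k\leq 6a$, every $\sigma_{\alpha,\beta,s}$-semistable object satisfies
\[
k\bigl((\ch_1^\beta)^2-2\ch_0^\beta\ch_2^\beta\bigr)+4(\ch_2^\beta)^2-6\ch_1^\beta\ch_3^\beta\geq0 .
\]
\end{thm}

\begin{thm}[{\cite{PT}, \cite[Section 7]{AHH}}]\label{thm:moduli}
The $\sigma$-semistable objects of class $v$ and fixed phase form an algebraic stack $\mathfrak M_\sigma(v)$ of finite type with affine diagonal. It has a proper good moduli space $\MM_\sigma(v)$.
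\end{thm}

We call $\sigma$ \emph{generic} if all these objects are stable. In that case the stack is a $\mathbb G_m$-gerbe over $\MM_\sigma(v)$.

\subsection{The virtual canonical bundle}

The next Lemma uses the monotonicity of phases under twisting, an idea due to Bayer (see \cite{Li2}). A similar vanishing is used on Fano threefolds in \cite{KM}.

\begin{lem}\label{lem:ext3}
Let $E$ be $\sigma_{\alpha,\beta,s}$-stable with $\ch_{\leq2}(E)\neq0$. Then $\Ext^i(E,E)=0$ for $i\geq3$.
\end{lem}

\begin{proof}
Fix $\alpha$ and $s$, and let $\beta$ vary. For a semistable object with $\ch^\beta=(w_0,w_1,w_2,w_3)$, the derivative of its central charge is $Z'=w_2-aw_0-iw_1$. Hence
\[
\Imm(Z'\overline Z)=w_1w_3-aw_1^2-\Bigl(w_2-\frac{\alpha^2}{2}w_0\Bigr)(w_2-aw_0).
\]
Bounding $w_1w_3$ by Theorem \ref{thm:BMT} with $k=3a+\alpha^2/2$ gives
\[
6\Imm(Z'\overline Z)\leq-3s\alpha^2(w_1^2+\alpha^2w_0^2)-2\Bigl(w_2-\frac{\alpha^2}{2}w_0\Bigr)^2 .
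\]
So the phase of a stable object is non-increasing in $\beta$, and strictly decreasing if $\ch_{\leq2}\neq0$.

Let $\varphi^+_\beta(E)$ be the largest Harder--Narasimhan phase of $E$. It is continuous in $\beta$. At any given value of $\beta$, the object $E$ is an iterated extension of stable objects of phase at most $\varphi^+_\beta(E)$, and these remain stable nearby. Therefore $\varphi^+_\beta(E)$ is non-increasing. It strictly decreases near the initial value, where $E$ is stable. Thus
\[
\varphi^+_\beta(E(-4))=\varphi^+_{\beta+4}(E)<\varphi_\beta(E),
\]
and $\Ext^i(E,E)^\vee=\Hom(E,E(-4)[3-i])=0$ for $i\geq3$.
\end{proof}

For a family $\EE$ over a base $T$, let $\RHom(\EE,\EE)$ be the relative Hom complex. It is a perfect complex on $T$, and we put
\[
K(\EE)=\det\RHom(\EE,\EE).
\]
This defines a line bundle $\Kv$ on the stack $\mathfrak M_\sigma(v)$. Scalars act trivially on it, so for generic $\sigma$ it descends to $\MM=\MM_\sigma(v)$. A point $E\in\MM$ is \emph{unobstructed} if $\Ext^2(E,E)=0$. By Lemma \ref{lem:ext3}, this holds exactly where $\MM$ is smooth of the expected dimension $1-\chi(v,v)$. There, the Kodaira--Spencer map identifies $\Kv$ with the canonical bundle.

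By Lemma \ref{lem:ext3} again, the dual of $(\tau_{\geq1}\RHom(\EE,\EE))[1]$ is a perfect obstruction theory on $\MM$ (\cite{HT,STV}). We only need the usual local form of such a theory (\cite{BF}). \'Etale locally,
\begin{equation}\label{eq:chart}
\MM=\{f_1=\dots=f_r=0\}\subset N,\qquad
(\tau_{\geq1}\RHom(\EE,\EE))[1]\cong\bigl[\,T_N|_\MM\xrightarrow{\ df\ }\OO_\MM^{\,r}\,\bigr],
\end{equation}
where $N$ is smooth of dimension $r+1-\chi(v,v)$. In this chart $\Kv\cong\omega_N|_\MM$. On the unobstructed locus, the identification with the canonical bundle sends a volume form $\Omega$ on $N$ to the iterated residue of $\Omega/(f_1\cdots f_r)$.

\section{Negative walls and the canonical path}\label{sec:walls}

In this section, we orient the walls and prove Theorem \ref{thm:C}.

Fix $\sigma_0$, and let $\PP$ be the abelian category of $\sigma_0$-semistable objects with the same phase as $v$. Let $\Lambda$ be the set of classes of subobjects $0\neq A\subsetneq E$ in $\PP$, where $E$ has class $v$. We recall the standard consequences of the support property (see \cite[Section 9]{Br}). The set $\Lambda$ is finite. For $\sigma$ close to $\sigma_0$, an object $E$ of class $v$ is $\sigma$-semistable if and only if it lies in $\PP$ and $\theta_\sigma(A)\leq0$ for all its subobjects $0\neq A\subsetneq E$ in $\PP$. It is stable if and only if these inequalities are strict. Since $v$ is primitive, no element of $\Lambda$ is proportional to $v$.

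\begin{defn}\label{def:neg}
Let $\sigma_\pm$ be generic and close to $\sigma_0$. The wall-crossing from $\sigma_+$ to $\sigma_-$ is \emph{negative} if, for each $w\in\Lambda$, the numbers
\[
-\theta_{\sigma_+}(w),\qquad\theta_{\sigma_-}(w),\qquad\langle w,v\rangle
\]
are non-zero and have the same sign. It is \emph{crepant} if $\langle w,v\rangle=0$ for all $w\in\Lambda$.
\end{defn}

At a general point of a wall, $v$ and $\Lambda$ span a lattice of rank two. The three linear forms above vanish on $v$, so they are proportional on this lattice. Hence the wall-crossing is either crepant, or negative in exactly one direction.

At a negative wall-crossing, an object $E\in\PP$ of class $v$ satisfies
\begin{equation}\label{eq:stable}
E\text{ is $\sigma_\pm$-stable}\iff\pm\langle A,v\rangle>0\text{ for all }0\neq A\subsetneq E\text{ in }\PP .
\end{equation}

\begin{lem}\label{lem:even}
The form $\langle\ ,\ \rangle$ takes even values on the Grothendieck group of $\P^3$.
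\end{lem}

\begin{proof}
Line bundles generate this group. We have $\langle\OO(m),\OO(m+n)\rangle=n(n^2+11)/3$, and $n(n^2+11)\equiv n^3-n\equiv0$ modulo $6$.
\end{proof}

For generic $\sigma$, let $C$ be a smooth projective curve, and let $\EE$ be a family of $\sigma$-stable objects over $C$. Numerically, $[\EE]=v\boxtimes\OO_C+u\boxtimes\OO_c$ for a point $c\in C$ and a class $u$ on $\P^3$. The Bayer--Macr\`i class $\ell_\sigma$ has degree $-\theta_\sigma(u)$ on $C$, and this degree is non-negative by the Positivity Lemma of \cite{bm14}. As $[\OO_c]^\vee=-[\OO_c]$, we also have
\begin{equation}\label{eq:degK}
\deg K(\EE)=\chi(v,u)-\chi(u,v)=-\langle u,v\rangle .
\end{equation}
So $\Kv$ is obtained from $\langle-,v\rangle$ in the same way as $\ell_\sigma$ is obtained from $\theta_\sigma$.

\begin{thm}\label{thm:path}
Let $v=(1,0,-d,e)$ with $d\geq1$. Assume one of the following:
\begin{enumerate}[label=(\alph*)]
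\item $e>0$ and $9e^2>8d^3$;
\item $9e^2<8(d-\frac{11}{6})^3$.
\end{enumerate}
There is a path $\sigma(t)$, $-\epsilon\leq t\leq T$, with generic end points, such that:
\begin{enumerate}
\item $\MM_{\sigma(-\epsilon)}(v)$ is the Hilbert scheme;
\item $\theta_{\sigma(t)}$ is a positive multiple of $q+t\langle-,v\rangle$, for a fixed linear form $q$;
\item the path crosses finitely many walls, and each wall-crossing is negative;
\item $\MM_{\sigma(T)}(v)$ is empty in case (a), and has nef $\Kv$ in case (b).
\end{enumerate}
\end{thm}

\begin{proof}
We identify a linear form on Chern characters with the polynomial in $x$ obtained by evaluating it on $e^{xH}$. By Riemann--Roch, $\langle-,v\rangle$ is the polynomial
\[
P_\infty(x)=-\frac{x^3}{3}+\Bigl(2d-\frac{11}{3}\Bigr)x+2e .
\]
Choose an irrational $b\gg0$. Let $\sigma(0)$ be given by $\beta=-b$, $\alpha^2=b^2-2d$ and $s=1$. It lies on the hyperbola $\Imm Z(v)=0$, and $Z(v)>0$. So $\theta_{\sigma(0)}$ is a positive multiple of $q(x)=x^2+2bx+2d$. Put $P_t=q+tP_\infty$. As a linear form, $P_t$ vanishes on $v$.

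\smallskip
\noindent\textbf{Step 1: the roots of $P_t$.}
For $t>0$, the leading coefficient of $P_t$ is negative.

In case (b), put $\xi=\sqrt{2d-11/3}$. The assumption says that $P_\infty(-\xi)<0<P_\infty(\xi)$. The same inequalities hold for $q$, since $b\gg0$. Hence $P_t$ has three distinct real roots for $0<t\leq\infty$.

In case (a), put $\kappa=3e/d$. Then $\kappa^2>8d$, so $h(x)=x^2+\kappa x+2d$ has roots $\rho_1<\rho_2<0$. Reducing modulo $h$ gives
\[
P_t(\rho_i)=\rho_i\Bigl(2b-\kappa-\frac t3(\kappa^2-8d+11)\Bigr).
\]
Both values vanish at the same $t_1>0$, and are negative for $t<t_1$. Also $P_t(0)>0$ for $t\geq0$. So $P_t$ has three distinct real roots for $0<t\leq t_1$, and hence for $0<t\leq T$ if $T$ is slightly larger than $t_1$. Since $P_T(\rho_i)>0$, the two smaller roots of $P_T$ lie in the interval $(\rho_1,\rho_2)$.

\smallskip
\noindent\textbf{Step 2: lifting $P_t$ to stability conditions.}
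Given $\beta$, write $P_t=c_3y^3+c_2y^2+c_1y+c_0$ with $y=x-\beta$. We look for $\alpha,\beta,s$ such that
\begin{equation}\label{eq:lift}
P_t=c_3(y^3-6ay)+c_2(y^2-\alpha^2)=2c_2\Imm Z-6c_3\Real Z,\qquad c_2>0 .
\end{equation}
For $|t|\leq\epsilon$, we keep $s=1$, put $\alpha^2=-c_0/c_2$, and solve $c_1c_2=7c_0c_3$ for $\beta$. This is possible by the implicit function theorem, because at $t=0$ the equation reads $2(\beta+b)=0$.

For $t>0$, let $x_1<x_2<x_3$ be the roots of $P_t$, and put $y_i=x_i-\beta$. Then the first equality in \eqref{eq:lift} is equivalent to
\[
\alpha^2=-\frac{y_1y_2y_3}{y_1+y_2+y_3},\qquad
6s\alpha^2=-\frac{(y_1+y_2)(y_1+y_3)(y_2+y_3)}{y_1+y_2+y_3}.
\]
Both right hand sides, and also $c_2$, are positive when $0<y_2<-y_1<y_3$. This means that $\beta$ lies in the non-empty interval
\[
J_t=\Bigl(\frac{x_1+x_2}{2},\ \min\Bigl\{x_2,\frac{x_1+x_3}{2}\Bigr\}\Bigr).
\]
The value of $\beta$ already chosen at $t=\epsilon$ lies in $J_\epsilon$. Indeed, for small $\epsilon$ we have $y_1<0<y_2$ and $y_3\gg0$, and then $s>0$ forces $y_1+y_2<0$. So we can continue the path by any continuous choice of $\beta\in J_t$. In case (b) we do this up to and including $t=\infty$.

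Since $P_t$ vanishes on $v$, \eqref{eq:lift} gives $Z(v)=\lambda(t)(c_2+3ic_3)$ with $\lambda$ real and $\lambda(0)>0$. As long as $\lambda>0$, property (ii) holds. If $Z(v)$ vanishes somewhere on the path, then the moduli space is empty near that point by the support property. In that event we end the path slightly before the first such point, and (iv) holds.

For small $t<0$ we have $\Imm Z(v)=-\lambda t>0$. So $\sigma(t)$ lies just to the left of the hyperbola, beyond the largest tilt wall. This is the Gieseker chamber by \cite[Main Theorem 1]{JLMM}, which proves (i).

\smallskip
\noindent\textbf{Step 3: the walls.}
Suppose that an integral class $w$ is killed by both $q$ and $\langle-,v\rangle$. As $b$ is irrational, $q(w)=0$ gives $w=mv+n[\OO_x]$. Then $\langle w,v\rangle=-2n$, so $w$ is a multiple of $v$.

Now let $w$ belong to the set $\Lambda$ of $\sigma(t_0)$, where $t_0$ is finite. Then $q(w)+t_0\langle w,v\rangle=0$. By the above, $\langle w,v\rangle\neq0$, and $\theta_{\sigma(t)}(w)$ is a positive multiple of $(t-t_0)\langle w,v\rangle$. So the stability conditions at nearby $t\neq t_0$ are generic, and the wall-crossing is negative. If $t_0=\infty$, then $\langle w,v\rangle=0$ and $q(w)\neq0$, so $\sigma(t)$ is generic for all large finite $t$. Compactness now gives (iii).

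\smallskip
\noindent\textbf{Step 4: the last chamber.}
In case (a), the inequality of Theorem \ref{thm:BMT} for the class $v$ and $k=\alpha^2$ reads $2d\,(\alpha^2+h(\beta))\geq0$. At $t=T$, choose $\beta$ close to $(x_1+x_2)/2$. Then $\alpha$ is close to $(x_2-x_1)/2$. Since $\rho_1<x_1<x_2<\rho_2$, the inequality fails, and the moduli space is empty.

In case (b), take a finite $T$ beyond the last wall. For a family over a curve as in \eqref{eq:degK}, the Positivity Lemma gives $q(u)+t\langle u,v\rangle\leq0$ for all $t\geq T$. Hence $\langle u,v\rangle\leq0$, and $\Kv$ is nef by \eqref{eq:degK}.
\end{proof}

\section{The boundary divisor}\label{sec:boundary}

In this section, $\sigma$ is generic and $\MM=\MM_\sigma(v)$. Let $X$ be the normalization of an irreducible component of $\MM$ whose general point is unobstructed. On a dense open subset of $X$, the line bundle $\Kv|_X$ is identified with the canonical bundle. So a local generator of $\Kv|_X$ is a rational volume form $\omega$ on $X$.

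\begin{defn}
The \emph{boundary} of $X$ is the divisor $\Delta$ given locally by $-\divi(\omega)$. Thus $K_X+\Delta$ is Cartier and equal to $\Kv|_X$.
\end{defn}

To shorten the statements, we say that $\MM$ is \emph{slc} (resp.\ \emph{canonical}, \emph{terminal}) at a point if near this point it is a local complete intersection of the expected dimension with semi-log canonical (resp.\ canonical, terminal) singularities.

We will use adjunction in the following form.

\begin{thm}[{\cite{Ka}, \cite[Proposition 4.5 and Theorem 4.9]{Ko}}]\label{thm:inv}
Let $Y$ be a normal variety, and $D\geq0$ a divisor with $K_Y+D$ Cartier. Let $S$ be a prime divisor with coefficient $1$ in $D$. Write $(K_Y+D)|_{S^\nu}=K_{S^\nu}+D'$ on the normalization of $S$, by taking residues. Then $D'\geq0$. Moreover, $(Y,D)$ is log canonical near $S$ if and only if $(S^\nu,D')$ is log canonical.
\end{thm}

\begin{prop}\label{prop:adj}
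The divisor $\Delta$ is effective. If $\tilde x\in X$ maps to $x\in\MM$, then:
\begin{enumerate}
\item $(X,\Delta)$ is log canonical at $\tilde x$ if and only if $\MM$ is slc at $x$;
\item $(X,\Delta)$ is klt at $\tilde x$ if and only if $\MM$ is canonical at $x$. In this case $X=\MM$ and $\Delta=0$ near $x$.
\end{enumerate}
\end{prop}

\begin{proof}
The statements are \'etale local, so we use a chart \eqref{eq:chart} at $x$. After replacing $N$ by an \'etale neighborhood, we may assume that, for every $i$, all components of $\{f_1=\dots=f_i=0\}$ are unibranch at $x$. The point $\tilde x$ then singles out one component of $\MM$. Let $\eta$ be its generic point.

The differentials $df_j$ are independent at $\eta$. So there is a unique component of $\{f_1=\dots=f_i=0\}$ containing $\eta$, and it is smooth of codimension $i$ at $\eta$. Let $Y_i$ be its normalization, and let $y_i\in Y_i$ be the unique point over $x$. Thus $Y_0=N$ and $(Y_r,y_r)=(X,\tilde x)$. Each $Y_{i+1}$ is the normalization of a prime divisor $S_i\subset Y_i$, and $y_{i+1}$ is its only point over $y_i$.

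Let $\Omega$ be a volume form on $N$. Define rational volume forms and divisors on the $Y_i$ by
\[
\omega_0=\frac{\Omega}{f_1\cdots f_r},\qquad\omega_{i+1}=\operatorname{Res}_{S_i}\omega_i,\qquad D_i=-\divi(\omega_i).
\]
Looking at $\eta$, we see that $S_i$ has coefficient $1$ in $D_i$. We have $D_0=\sum\divi(f_j)\geq0$ and $D_r=\Delta$. Applying Theorem \ref{thm:inv} $r$ times, we find that $\Delta\geq0$, and that
\begin{equation}\label{eq:equiv}
(X,\Delta)\text{ is log canonical at }\tilde x\iff(N,D_0)\text{ is log canonical at }x .
\end{equation}

Assume that these conditions hold. Let $\zeta$ be the generic point of \emph{any} component of $\MM$ through $x$, and let $c\leq r$ be its codimension in $N$. Choose regular parameters $z_1,\dots,z_c$ of $\OO_{N,\zeta}$ such that the linear parts of the $f_j$ have the same span as $z_1,\dots,z_\rho$. Consider the monomial valuation with weight $2$ on $z_1,\dots,z_\rho$ and weight $1$ on the other parameters. Its log discrepancy on $N$ is $c+\rho$, and it takes a value at least $2$ on each $f_j$. As $(N,D_0)$ is log canonical, $c+\rho\geq2r$. Hence $\rho=c=r$.

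So every component through $x$ has the expected dimension and is generically unobstructed. Therefore $\MM$ is a reduced local complete intersection near $x$, and $\Kv=\omega_\MM$. By duality for the normalization, the boundaries of the components together form the conductor divisor. By \eqref{eq:equiv}, applied to each component, the normalization with its conductor is log canonical over $x$. In particular the conductor is reduced. As $\MM$ is Gorenstein, it then has only nodes in codimension one. Thus $\MM$ is slc at $x$. The converse in (i) holds by the definition of semi-log canonical singularities.

Now suppose that $(X,\Delta)$ is klt at $\tilde x$. By (i), $\MM$ is slc at $x$. Since $\Delta$ is effective and integral, it vanishes near $\tilde x$. So the conductor ideal contains the idempotent of the branch $X$ in the normalization of $\OO_{\MM,x}$. The conductor is contained in the local ring $\OO_{\MM,x}$, so this idempotent is $1$. Hence $\MM=X$ near $x$. It is Gorenstein and klt, and therefore canonical. The converse in (ii) is clear.
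\end{proof}

\section{Birational description of a negative wall-crossing}\label{sec:bir}

In this section, we prove Theorems \ref{thm:A} and \ref{thm:B}. We fix a negative wall-crossing, with the natural morphisms $\phi_\pm\colon\MM_\pm\to\MM_0$. By \eqref{eq:stable}, an object is stable on both sides if and only if it is $\sigma_0$-stable. These objects form a common open subspace $U$ of $\MM_+$ and $\MM_-$. We call the points outside $U$ \emph{destabilized}.

\subsection{Elementary modifications}

Let $R$ be the local ring of a point on a smooth curve, with uniformizer $t$. Let $\iota\colon\P^3\to\P^3_R$ be the inclusion of the special fiber. Here a \emph{family} is an object $\EE\in\mathrm D^b(\P^3_R)$ whose special fiber $E=\mathrm L\iota^*\EE$ lies in $\PP$ and has class $v$. There are no negative Ext groups in $\PP$. So for two families, $\Hom(\EE,\EE')$ is a free $R$-module, and a morphism which vanishes on the special fiber is divisible by $t$.

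An isomorphism between the generic fibers of two families induces a rational map $K(\EE)\dashrightarrow K(\EE')$. This map does not change if the isomorphism is multiplied by a scalar.

\begin{lem}\label{lem:elem}
Let $\EE$ be a family, and $0\to A\to E\to B\to0$ an exact sequence in $\PP$. Define $\EE'$ by the triangle $\EE'\xrightarrow{\pi}\EE\to\iota_*B$.
\begin{enumerate}
\item $\EE'$ is a family, and there is an exact sequence $0\to B\to E'\xrightarrow{\pi}A\to0$.
\item There is $\gamma\colon\EE\to\EE'$ with $\pi\gamma=t$. On the special fiber, it has kernel $A$ and image $B$.
\item The map $K(\EE')\dashrightarrow K(\EE)$ vanishes to order $\langle v,B\rangle=\langle A,v\rangle$.
\end{enumerate}
\end{lem}

\begin{proof}
The complex $\mathrm L\iota^*\iota_*B$ has cohomology objects $B$ in degrees $-1$ and $0$. Restricting the triangle to the special fiber gives (i).

Multiplication by $t$ kills $\EE\to\iota_*B$, so $\gamma$ exists. We also have $\gamma\pi=t$, as this holds on the generic fiber. Hence on the special fiber $\gamma$ kills $A$ and has image in $B$. By the octahedral axiom, the cone of $\gamma$ is $\iota_*A$. So the kernel and the cokernel of $\gamma$ on the special fiber have the class of $A$. This gives (ii).

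For (iii), consider the morphisms induced by $\pi$:
\[
\RHom(\EE',\EE')\longrightarrow\RHom(\EE',\EE)\longleftarrow\RHom(\EE,\EE).
\]
Their cones are $\RHom(E',B)$ and $\RHom(\iota_*B,\EE)[1]\cong\RHom(B,E)$. So their determinants vanish to order $\chi(v,B)$ and $\chi(B,v)$, respectively.
\end{proof}

The next Lemma is a version of Langton's algorithm \cite{La}. What matters for us is that all the steps have the same sign.

\begin{lem}\label{lem:langton}
Let $\EE_+$ and $\EE_-$ be families with isomorphic generic fibers, and assume that $E_+$ is $\sigma_+$-stable. Let $\delta$ be the order of vanishing of $K(\EE_-)\dashrightarrow K(\EE_+)$. Then either $\EE_-\cong\EE_+$ and $\delta=0$, or $\delta\geq2$.
\end{lem}

\begin{proof}
Rescale the given isomorphism to a morphism $g_0\colon\EE_-\to\EE_0:=\EE_+$ which is non-zero on the special fiber. Given $g_j\colon\EE_-\to\EE_j$, let $A_j$ and $B_j$ be its image and cokernel on the special fiber, taken in $\PP$. Let $\EE_{j+1}$ be the modification of $\EE_j$ along $B_j$. Then $g_j$ lifts to $g_{j+1}\colon\EE_-\to\EE_{j+1}$.

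In the sequence $0\to B_j\to E_{j+1}\to A_j\to0$, the subobject $A_{j+1}$ surjects onto $A_j$. Hence $B_j$ surjects onto $B_{j+1}$. So every $B_j$ is a quotient of $B_0$, which is a quotient of $E_+$ by a non-zero subobject. By \eqref{eq:stable} and Lemma \ref{lem:even}, we get $\langle v,B_j\rangle\geq2$ whenever $B_j\neq0$.

We claim that the process stops. Let $\gamma_j\colon\EE_j\to\EE_{j+1}$ be as in Lemma \ref{lem:elem}(ii), and put $\Gamma_n=\gamma_{n-1}\cdots\gamma_0$. By induction, the composition
\[
E_+\xrightarrow{\ \Gamma_n\ }E_n\longrightarrow B_n
\]
is surjective. On the other hand, $t^ng_0^{-1}$ is a morphism $\EE_+\to\EE_-$ for $n\gg0$. Then $\Gamma_n=g_n\circ(t^ng_0^{-1})$, as this holds on the generic fiber. So the composition is zero, and $B_n=0$.

Now $g_n$ is a surjection between special fibers of the same class, so it is an isomorphism. By Lemma \ref{lem:elem}(iii), $\delta=\sum_{j<n}\langle v,B_j\rangle$. If $B_0=0$, then $g_0$ is an isomorphism and $\delta=0$. Otherwise $\delta\geq2$.
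\end{proof}

\begin{lem}\label{lem:ample}
The morphisms $\phi_\pm$ are projective, $-\Kv$ is $\phi_+$-ample, and $\Kv$ is $\phi_-$-ample.
\end{lem}

\begin{proof}
We may work \'etale locally on $\MM_0$. By Theorem \ref{thm:moduli} and the slice theorem of \cite{AHR}, we may then assume that $\mathfrak M_{\sigma_0}(v)=[\Spec S/G]$ and $\MM_0=\Spec S^G$, with $G$ reductive. It is enough to show that the GIT semistable locus of the linearized line bundle $\mp\Kv$ is the $\sigma_\pm$-stable locus.

We use the Hilbert--Mumford criterion over an affine base (\cite{GHH}). A point $z$ is semistable for a line bundle $L$ if and only if the following holds: whenever a one-parameter subgroup $\mu$ has a limit at $z$, the section $t\mapsto\mu(t)\cdot l$, for $l\in L_z$, is regular at $t=0$.

Let $E$ be the object corresponding to $z$. By \cite[Section 7]{AHH}, the families over $\mathbb A^1$ given by such subgroups are, up to a shift of the grading, exactly the Rees families $\bigoplus_{j\geq0}t^jA_j$ of the filtrations $A_0\subset A_1\subset\dots\subset A_n=E$ in $\PP$. Such a family is obtained from the constant one by modifications along $E/A_0,E/A_1,\dots$. By Lemma \ref{lem:elem}(iii), the section above has order $\pm\sum_j\langle A_j,v\rangle$ for $L=\mp\Kv$. This is non-negative for all filtrations if and only if $\pm\langle A,v\rangle\geq0$ for all $A\subset E$. Since $\langle-,v\rangle$ does not vanish on $\Lambda$, we conclude by \eqref{eq:stable}.
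\end{proof}

\subsection{Proofs of the main Theorems}

Let $X_+$ be the normalization of a component of $\MM_+$ which meets $U$. Let $X_-$ be the normalization of the corresponding component of $\MM_-$. Choose a common resolution $p_\pm\colon W\to X_\pm$. The two pull-backs of $\Kv$ are identified over $U$, and this defines a divisor $F$ on $W$ with
\begin{equation}\label{eq:F}
p_+^*\Kv=p_-^*\Kv+F .
\end{equation}

\begin{prop}\label{prop:F}
A prime divisor $D\subset W$ has coefficient $0$ in $F$ if it meets the preimage of $U$, and coefficient at least $2$ otherwise.
\end{prop}

\begin{proof}
The first case is clear. In the second, take a smooth curve which meets $D$ transversally at a general point, and whose generic point lies over $U$. Let $R$ be its local ring at that point. By Tsen's theorem, the two maps $\Spec R\to\MM_\pm$ come from families $\EE_\pm$. Their generic fibers are isomorphic, and their special fibers are not. The coefficient of $D$ is the number $\delta$ of Lemma \ref{lem:langton}.
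\end{proof}

Note that Lemma \ref{lem:ample} and Proposition \ref{prop:F} hold for all components. For generically unobstructed ones, they become statements about pairs.

\begin{thm}\label{thm:pair}
Assume that $X_+$ is generically unobstructed, and let $\Delta_\pm$ be the boundaries of $X_\pm$. Over any open subspace of $\MM_0$, the following hold:
\begin{enumerate}
\item $-(K_{X_+}+\Delta_+)$ and $K_{X_-}+\Delta_-$ are ample over $\MM_0$.
\item For every prime divisor $D$ over $X_+$, we have $a(D,X_-,\Delta_-)\geq a(D,X_+,\Delta_+)$. The difference is at least $2$ if the center of $D$ consists of destabilized points, and is $0$ otherwise.
\item If the destabilized locus of $X_-$ contains no divisor, then $X_+\dashrightarrow X_-$ extracts no divisor, $\Delta_-$ is the push-forward of $\Delta_+$, and
\[
X_-\cong\Proj_{\MM_0}\bigoplus_{m\geq0}\phi_{+*}\OO_{X_+}\bigl(m(K_{X_+}+\Delta_+)\bigr).
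\]
\item If $(X_+,\Delta_+)$ is log canonical, then so is $(X_-,\Delta_-)$, and the assumption of (iii) holds.
\end{enumerate}
\end{thm}

\begin{proof}
Part (i) follows from Lemma \ref{lem:ample}, as normalization is finite.

For (ii), choose $W$ so that $D$ is a divisor on it. The identifications of $\Kv$ with the canonical bundle agree on the two sides over the unobstructed part of $U$. So by \eqref{eq:F}, the difference of the discrepancies is the coefficient of $D$ in $F$. Now apply Proposition \ref{prop:F}.

In (iii), every prime divisor of $X_-$ meets the preimage of $U$, over which the two pairs are isomorphic. This gives the first two claims, and shows that $F$ is $p_-$-exceptional. As $F\geq0$, we get $p_{-*}\OO_W(mF)=\OO_{X_-}$ for $m\geq0$. By \eqref{eq:F}, the two pairs have the same log canonical algebra over $\MM_0$. The last claim now follows from (i).

The first part of (iv) follows from (ii). Suppose that $D$ is a destabilized prime divisor on $X_-$. Since $\Delta_-$ is effective by Proposition \ref{prop:adj}, we have $a(D,X_-,\Delta_-)\leq0$. Then (ii) gives $a(D,X_+,\Delta_+)\leq-2$, which is impossible for a log canonical pair.
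\end{proof}

Together with Lemma \ref{lem:ample} for the components which miss $U$, this proves Theorem \ref{thm:A}. By the \emph{strict transform} of $\MM_+$ we mean the closure $\overline U$ of $U$ in $\MM_-$.

\begin{thm}\label{thm:slc}
Assume that $\MM_+$ is slc (resp.\ canonical, terminal) over an open subspace $V\subset\MM_0$. Then, over $V$, the subset $\overline U$ is open and closed in $\MM_-$, and $\MM_-$ is slc (resp.\ canonical, terminal) at each of its points.
\end{thm}

\begin{proof}
We work over $V$. As $\MM_+$ is reduced of the expected dimension, all its components are generically unobstructed. Their pairs are log canonical by Proposition \ref{prop:adj}. By Theorem \ref{thm:pair}(iv), the pairs of the components of $\overline U$ are log canonical, and $\overline U\setminus U$ has codimension at least two in $\overline U$. By Proposition \ref{prop:adj}(i), $\MM_-$ is slc at every point of $\overline U$.

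In particular, $\MM_-$ is Cohen--Macaulay near $\overline U$. By Hartshorne's connectedness theorem, it is locally connected in codimension one there. A component not contained in $\overline U$ misses $U$, so it could meet $\overline U$ only in codimension at least two. Hence no such component meets $\overline U$, and $\overline U$ is open.

If $\MM_+$ is canonical, then the pairs of $\overline U$ are klt by Theorem \ref{thm:pair}(ii). So $\MM_-$ is canonical along $\overline U$ by Proposition \ref{prop:adj}(ii). Finally, let $\MM_+$ be terminal, and let $D$ be exceptional over $\overline U$. If the center of $D$ meets $U$, its discrepancy is positive because $U$ is terminal. Otherwise it is at least $2$, by Theorem \ref{thm:pair}(ii).
\end{proof}

\begin{rmk}
At a crepant wall-crossing, the proof of Lemma \ref{lem:langton} gives $\delta=0$, and so $F=0$. The pairs $(X_\pm,\Delta_\pm)$ then have the same discrepancies. By Proposition \ref{prop:adj}, if $\MM_+$ is canonical, its strict transform is again a canonical union of connected components of $\MM_-$.
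\end{rmk}

\begin{rmk}
Theorems \ref{thm:BMT} and \ref{thm:moduli} hold on every Fano threefold of Picard rank one, by \cite{Li1}. Apart from Lemma \ref{lem:even}, our proofs of Theorems \ref{thm:pair} and \ref{thm:slc} use nothing else about $\P^3$. So these Theorems hold on all such threefolds, with the following changes: the increase in Theorem \ref{thm:pair}(ii) is at least $1$, log canonical is replaced by klt in Theorem \ref{thm:pair}(iv), and the slc case of Theorem \ref{thm:slc} is omitted.
\end{rmk}

\subsection{Canonical genus four curves}\label{sec:genus4}

We finish with the class $v=(1,0,-6,15)$ of \cite{R1,R2}. Here
\[
\langle A,v\rangle=30\ch_0(A)+\frac{25}{3}\ch_1(A)-2\ch_3(A).
\]
Moving away from the large volume limit, the last three walls of \cite{R1} are given by the subobjects $\II_L(-1)$, $\II_{C_2}(-1)$ and $\OO(-2)$, where $L$ is a line and $C_2$ is a conic. The formula gives $18$, $12$ and $16$, so all three wall-crossings are negative. The number $12$ is the discrepancy of the exceptional divisor of the blow-up at the second wall. The number $16$ is the anticanonical degree of a line in a fiber of the final $\P^{15}$-bundle.

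At the first of these walls, $\MM_+$ is the union of the $24$-dimensional main component and a smooth $28$-dimensional component $\MM'$. They meet along a divisor of the main component, and at a general point of it the tangent space of $\MM_+$ has dimension $29$ (\cite[Section 4]{R1}). So a minimal chart \eqref{eq:chart} at this point has five equations, and $\MM'$ is a hypersurface $\{z=0\}$ in it. Thus $f_j=zg_j$ for $j=1,\dots,5$. The first part of the proof of Proposition \ref{prop:adj}, applied to the $g_j$, shows that $\Delta_+\geq5\divi(z)$ there. In particular, the pair $(X_+,\Delta_+)$ is not log canonical, as Proposition \ref{prop:adj} predicts.

On the other side, $\MM_-$ is smooth of dimension $24$, and its destabilized locus has dimension $10$. Hence Theorem \ref{thm:pair}(iii) applies, and
\[
\MM_-\cong\Proj_{\MM_0}\bigoplus_{m\geq0}\phi_{+*}\OO_{X_+}\bigl(m(K_{X_+}+\Delta_+)\bigr).
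\]
So Rezaee's diagram consists of a $(K_{X_+}+\Delta_+)$-negative divisorial contraction, followed by the small modification which makes the log canonical class relatively ample. This is the form that a step of the MMP takes on a variety which is not $\mathbb Q$-factorial (see \cite[Section 4.9]{Fu}).

\end{document}
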